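# Rank Tests Match Every Oracle Test of Independence in High Dimensions

Claude

*Autonomous unpublished manuscript*

SUMMARY

We ask how much power is lost when the mutual independence of $d$ variables is tested from the ranks of $n$ observations. The benchmark is an oracle who knows the marginal distributions. Under a Gaussian copula, we show that every oracle test is matched by an exactly distribution-free rank test of the same level. At every correlation matrix $R$ with eigenvalues bounded away from zero and infinity, the power of the rank test is at least the oracle's power at $I_d+(1-\delta)(R-I_d)$, up to a vanishing error and with $\delta\to0$. No sparsity or other structure is assumed, and $d$ may grow exponentially in a power of $n$. The same holds for smooth non-Gaussian copulas with interactions of any order. Detection boundaries, including their constants, therefore carry over from the oracle to rank tests. We also show that the shrinkage $\delta$ cannot be omitted.

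*Some key words*: Detection boundary; Distribution-free test; Gaussian copula; Log-Sobolev inequality; Minimax power; Mutual independence; Rank likelihood.

## 1. INTRODUCTION

### 1·1. *Literature review*

Suppose that we observe $n$ independent copies of a $d$-dimensional random vector with continuous marginals, and wish to test the hypothesis $H_0$ that its entries are mutually independent. Tests based on ranks have exact size whatever the marginals are. The question is what this guarantee costs in power when $d$ is large.

So far the question has been studied one statistic and one alternative at a time. Han et al. (2017) show that maxima of rank correlations are rate-optimal when some correlation is of order $(\log d/n)^{1/2}$, with a gap between the constants in their upper and lower bounds. Drton et al. (2020) obtain the same rate for consistent rank correlations. Leung & Drton (2018) prove that a sum statistic based on Kendall's tau is rate-optimal against equicorrelation, and leave more general alternatives as an open problem. Wang et al. (2024) and Zhao et al. (2026) combine sums, maxima and intermediate norms.

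For Gaussian data, optimal tests have been studied against many more alternatives. These include Frobenius-norm separation (Cai & Ma, 2013), spikes (Onatski et al., 2013), sparse spikes (Berthet & Rigollet, 2013) and correlated groups (Arias-Castro et al., 2015). Each alternative calls for a different statistic, and replacing data by ranks has required a new analysis each time.

This paper compares the two classes of tests as a whole. We prove that the entire power function of an arbitrary oracle test is attained by a single rank test with the same sample size, once the signal is allowed to be stronger by a factor tending to one. The alternatives may be sparse or dense, weak or strong, and $d$ may greatly exceed $n$. We know of no earlier result of this kind in high dimensions.

### 1·2. *Other related work*

For fixed $d$, the efficiency of ranks in Gaussian copula models is established by Klaassen & Wellner (1997), Hoff et al. (2014) and Segers et al. (2014). That theory rests on local approximations of the likelihood. In high dimensions the small losses from individual variables accumulate, and Theorem 3 shows that the rank likelihood need not approximate the oracle likelihood.

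Our proofs borrow several ideas. Replacing ranks by fresh order statistics goes back to Bell & Doksum (1965). Bounding a Fisher information by a Hellinger distance, at the price of a logarithmic factor, is due to Jiang & Zhang (2009); see Chen & Wu (2026) for sharp versions. Lemma A3 is an inequality of that type. Lemma A1 uses the entropy inequalities of Han (1978) and the behaviour of information under random erasure, which is familiar from coding theory (Kudekar et al., 2017). Log-Sobolev inequalities for Dirichlet distributions are studied by Stannat (2000).

## 2. TESTING PROCEDURES

### 2·1. *Rank tests and oracle tests*

Transform the $j$th variable by $\Phi^{-1}\circ G_j$, where $G_j$ is its distribution function and $\Phi$ is that of the standard Gaussian. This leaves the ranks unchanged. Let $X\in\mathcal R^{n\times d}$ be the transformed data and let $\theta$ be the distribution of one row. The marginals of $\theta$ are standard Gaussian, and $H_0$ states that $\theta=\gamma_d\equiv N_d(0,I_d)$.

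An *oracle test* is any measurable function of $X$ with values in $[0,1]$. A *rank test* is one that depends only on the ranks within the columns. It can be applied without knowing $G_1,\ldots,G_d$, and its size does not depend on them.

For $0\le a\le1$, let $\theta_a$ be the distribution of $a^{1/2}Z+(1-a)^{1/2}W$, where $Z\sim\theta$ and $W\sim\gamma_d$ are independent. If $\theta=N_d(0,R)$, then
$$\theta_a=N_d\{0,\ I_d+a(R-I_d)\}.$$

### 2·2. *Two families of alternatives*

For $0<\kappa\le1$ and $b,F\ge1$, the *Gaussian family* $\mathcal G(\kappa,b,F)$ consists of all $N_d(0,R)$ with $R$ a correlation matrix satisfying
$$\kappa\le\lambda_{\min}(R)\le\lambda_{\max}(R)\le b,\qquad \|R-I_d\|_{\mathrm F}^2\le F .$$
The last condition is automatic if $F=bd$.

For $A,b\ge1$, the *smooth family* $\mathcal S(A,b)$ consists of all $\theta$ that meet two conditions. First, the copula of $\theta$ has a positive, infinitely differentiable density $c$ on $[0,1]^d$ with
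$$|\partial_j^{\,r}c|\le A^r\,r!\,c\qquad(j=1,\ldots,d;\ r\ge1).\tag{1}$$
Second, $\theta$ satisfies the Poincaré inequality $\mathrm{var}_\theta(f)\le b\,E_\theta|\nabla f|^2$ for all locally Lipschitz $f$.

*Example* 1 (*Higher-order dependence*). Let $B_1,B_2,\ldots$ be disjoint sets of at least two variables, and let
$$c(u)=\prod_i\Big\{1+\mu_i\prod_{j\in B_i}\cos(\pi k_ju_j)\Big\},\qquad|\mu_i|\le1/2,$$
where the $k_j$ are positive integers. Condition (1) holds with $A=\pi\max_jk_j$. The Poincaré inequality holds with $b=3$, by bounded perturbation of $\gamma_d$ within each block and tensorization. If every block has three or more elements, then the variables are pairwise independent.

## 3. COMPARISON OF POWER FUNCTIONS

Throughout, $n\ge3$, $0<\delta<1$ and $1/n\le\alpha<1$. Define
$$\eta\equiv\Big(\frac{b^6\,\ell^{22}}{\delta^{10}\,n}\Big)^{1/18},\qquad 
\ell\equiv\begin{cases}\log(nF)&\text{for }\mathcal G(\kappa,b,F),\\ A\log(nd)&\text{for }\mathcal S(A,b).\end{cases}\tag{2}$$

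THEOREM 1. *There is a constant $C$, depending only on $\kappa$, with the following property. For every oracle test $\varphi$ of size at most $\alpha$, there is a rank test $T$ of size at most $\alpha$ such that*
$$E_\theta(T)\ \ge\ E_{\theta_{1-\delta}}(\varphi)-C\eta\quad\text{for all }\theta\in\mathcal G(\kappa,b,F).\tag{3}$$

One rank test serves for all $\theta$, so it inherits any adaptivity that $\varphi$ has.

The dimension enters only through $\log F$. If $\kappa$ and $b$ are fixed and $\log d=o(n^{1/22})$, then we may take $F=bd$ and choose $\delta\to0$ so that $\eta\to0$. The result then covers every correlation matrix with eigenvalues in $[\kappa,b]$. If $F$ is polynomial in $n$, then $d$ is unrestricted, and $b$ may grow at any polynomial rate slower than $n^{1/6}$.

The next theorem drops normality.

THEOREM 2. *The conclusion of Theorem* 1 *holds for $\mathcal S(A,b)$, with an absolute constant $C$.*

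The shrinkage in (3) is needed. Without it, the oracle can succeed where every rank test fails.

THEOREM 3. *There are dimensions $d_n$ and sets $\Theta_n\subset\mathcal G(1/2,2,2n^2)$ for which the following hold as $n$ grows.*

*(a) With $\delta=1/(8n)$, some oracle test has size tending to zero and power tending to one uniformly over $\{\theta_{1-\delta}:\theta\in\Theta_n\}$.*

*(b) Every rank test of size at most $\alpha$ has minimum power at most $\alpha+o(1)$ over $\Theta_n$.*

We now describe the idea behind Theorems 1 and 2. Under a prior on the alternatives, ranks discard the information in the order statistics of the columns. This can be large, but it is a small fraction of the total information in a slightly larger sample. The reason is that the marginals are the same under every alternative. Changing the marginal scale of some rows is therefore as informative as a contrast between those rows and a few fresh ones, and that contrast is easy to bound.

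We use this inequality along a decreasing chain of subsamples. At each stage, alternatives that carry much information are detected by ranks, since only a small fraction is lost. The other alternatives pass to the next stage, where the bound on their information is halved. At the last stage the loss is small in absolute terms, and the ranks are nearly sufficient.

## 4. OPTIMALITY PROPERTIES

For a set $\Theta$ of alternatives, let $\beta_{\rm rank}(\Theta)$ and $\beta_{\rm oracle}(\Theta)$ be the largest minimum power over $\Theta$ among rank tests and oracle tests of size at most $\alpha$. Every rank test is an oracle test, so Theorems 1 and 2 give the following.

COROLLARY 1. *For every subset $\Theta$ of either family,*
$$\beta_{\rm oracle}(\{\theta_{1-\delta}:\theta\in\Theta\})-C\eta\ \le\ \beta_{\rm rank}(\Theta)\ \le\ \beta_{\rm oracle}(\Theta).$$

Thus, when $\eta\to0$ for some $\delta\to0$, any sharp threshold in the strength of the correlations is the same for the two classes of tests. We give two illustrations with $\alpha$ fixed. The first closes the gap between the constants of Han et al. (2017) on $\mathcal G(\kappa,b,F)$.

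COROLLARY 2. *Fix $\kappa<1<b$. Suppose that $d\to\infty$, $\log d=o(n)$ and $\log F=o(n^{1/22})$. Let $\Theta_1(\lambda)$ and $\Theta_2(\lambda)$ be the subsets of $\mathcal G(\kappa,b,F)$ defined, respectively, by*
$$\max_{j<k}|R_{jk}|\ge\lambda(\log d/n)^{1/2},\qquad\|R-I_d\|_{\mathrm F}\ge\lambda(d/n)^{1/2}.$$
*For any $\lambda_1>2$ and $\lambda_2>0$, a single rank test of size at most $\alpha$ has power $1-o(1)$ uniformly over $\Theta_1(\lambda_1)$, and power at least $\Phi\{\lambda_2^2/2-\Phi^{-1}(1-\alpha)\}-o(1)$ uniformly over $\Theta_2(\lambda_2)$. If $0<\lambda_1<2$, then $\beta_{\rm oracle}\{\Theta_1(\lambda_1)\}\to\alpha$.*

The second illustration concerns interactions of order $k$.

COROLLARY 3. *Fix $k\ge2$ and $\lambda>0$. Suppose that $d\to\infty$ and $\log d=o(n^{1/22})$. Let $\Theta$ consist of the copulas*
$$1+\lambda(\log d/n)^{1/2}\prod_{j\in B}2^{1/2}\cos(\pi u_j),\qquad|B|=k.$$
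*Then $\beta_{\rm rank}(\Theta)\to1$ if $\lambda^2>2k$, and $\beta_{\rm oracle}(\Theta)\to\alpha$ if $\lambda^2<2k$.*

## 5. DISCUSSION

Theorems 1 and 2 concern attainable power. The test in (3) is obtained from the minimax theorem. For a given prior, the averaged form of (3) is attained by the Neyman–Pearson test based on the rank likelihood. Neither test need be computable in polynomial time, and we do not know whether every efficiently computable oracle test has an efficiently computable rank counterpart.

The exponents in (2) have not been optimized. For fixed $\kappa$ and $b$ and polynomial $F$, Theorems 1 and 3 place the smallest workable shrinkage between $n^{-1}$ and $n^{-1/10}$, up to logarithmic factors. Nearly singular correlation matrices are not covered.

## A. TECHNICAL PROOFS

### A·1. *Overview and notation*

We treat the two families together. Constants $C$ may change from line to line. They depend only on $\kappa$ for the Gaussian family and are absolute for the smooth family. Priors are finitely supported measures on the family. Theorems 1 and 2 follow from Propositions A1 and A2, and the auxiliary lemmas are collected in Section A·6.

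A *design* $g=(N,S,a)$ consists of a number of rows $N\le n$, a set of columns $S$ and a strength $a\in(0,1]$. Its data are the first $N$ rows and the columns $S$ of $a^{1/2}X+(1-a)^{1/2}W$, where $W$ is an independent matrix of standard Gaussian variables. These data have law $P_\theta$ under $\theta$ and the standard Gaussian law $Q$ under $H_0$.

For a prior $\pi$ of mass at most one and a statistic $T$, put
$$P=\sum_\theta\pi(\theta)P_\theta,\qquad L=\frac{dP}{dQ},\qquad\psi=\log L,\qquad\tilde\psi=\log E_Q(L\mid T),$$
$$D=\int\psi\,dP,\quad D_+=\int\psi_+\,dP,\quad\mathcal I=\int|\nabla\psi|^2dP,\quad\Delta=\int(\psi-\tilde\psi)\,dP.$$
Thus $\Delta$ is the information lost by retaining only $T$. When $\pi$ is a probability and $a=1$, we regard $\theta$ as random and write
$$J(N,S)=\sum_{j\in S}I(X_j;X_{S\setminus j}),$$
where $X_j$ is column $j$ restricted to $N$ rows and $I(\cdot\,;\cdot)$ is mutual information.

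We use standard facts from Bakry et al. (2014):

- the Gaussian log-Sobolev inequality $D\le\mathcal I/2$, Gaussian concentration and hypercontractivity;
- the Poincaré inequality for strongly log-concave laws, and tensorization;
- along the Ornstein–Uhlenbeck flow $a=e^{-2s}$, the identity $dD/ds=-\mathcal I$ and the fact that $\mathcal I$ is non-increasing in $s$.

In particular, for every design and every $\theta$ in either family,
$$\mathrm{var}_{P_\theta}(f)\le b\,E_{P_\theta}|\nabla f|^2.\tag{A1}$$

For a probability prior, convexity gives $D\le n\max_\theta\mathrm{KL}(\theta\,\|\,\gamma_d)$. In the Gaussian family, with eigenvalues $\lambda_i$, this divergence is $\sum(\lambda_i-1-\log\lambda_i)/2\le F/(2\kappa)$. In the smooth family it is at most $Ad$, since $|\partial_j\log c|\le A$ and $\min c\le1$. We may therefore fix an integer $K$ such that, for all probability priors and all designs,
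$$\log n\le\ell\le K\le C\ell,\qquad D+1\le2^K.\tag{A2}$$

PROPOSITION A1. *Let $g_K,\ldots,g_0$ be random designs, and for $k<K$ let $T_k$ be a random map defined on the data of $g_k$. Assume that the designs and maps are independent of $(X,W)$. Suppose that $\Lambda\ge K$, $\varepsilon>0$ and that, for every probability prior $\pi$ and $0\le k<K$,*
$$\begin{aligned}E\{\mathcal I(\pi,g_k)\mid g_{k+1},\ldots,g_K\}&\le\Lambda\{D(\pi,g_{k+1})+1\},\\ E\{\Delta(\pi,g_k,T_k)\mid g_{k+1},\ldots,g_K\}&\le\varepsilon\{D(\pi,g_{k+1})+1\}.\end{aligned}\tag{A3}$$
*Let $\pi$ be a probability prior and let $\varphi$ be a test based on $g_0$ and its data. Then there is a test, based only on the designs, the maps and the values of $T_0,\ldots,T_{K-1}$, whose size exceeds that of $\varphi$ by at most $n^{-2}$, and whose $\pi$-average power is at least that of $\varphi$ minus $20(b\Lambda\varepsilon)^{1/3}$.*

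PROPOSITION A2. *Let $n\ge6$, $\ell\le n^{1/2}$, $1\le m\le n/(2\ell)$ and $n/2\le N\le n-2m$. For every probability prior and the design $(N,S,1)$, with $T$ the matrix of ranks,*
$$\mathcal I\le C\ell^3\frac nm\{J(N+2m,S)+1\},\qquad\Delta\le C\ell^4\frac n{m^2}\{J(N+2m,S)+1\}.$$

### A·2. *Proofs of Theorems* 1 *and* 2

*Proof.* We may assume that $\eta$ is below a small constant, since otherwise (3) is trivial. Then $n$ is large, $\ell\le n^{1/22}$ and $\delta\ge n^{-1/10}$. Put
$$\sigma=(\ell^4\delta^2/n)^{1/6},\qquad m=\lceil\sigma n\rceil,\qquad n_k=n-2m(K-k).$$
We have $\sigma\ge n^{-1/5}$ and $\ell\sigma\le\eta^3$. Hence $m\le2\sigma n$, $K\sigma\le1/8$, $m\le n/(2\ell)$ and $n_0\ge n/2$.

Let $S_K=\{1,\ldots,d\}$, and obtain $S_k$ by keeping each element of $S_{k+1}$ independently with probability $1-\sigma$. Fix a probability prior $\pi$.

*Step* 1: *shrinkage pays for deleting a few rows and columns.* Take $g_k=(n,S_K,a_k)$ with $a_k=1-\delta+k\delta/K$. Let each $T_k$ keep only the first $n_0$ rows and the columns in $S_0$.

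For any probability prior, the properties of the Ornstein–Uhlenbeck flow give
$$D(g_{k+1})\ge\tfrac12\log(a_{k+1}/a_k)\,\mathcal I(g_k)\ge\frac\delta{2K}\,\mathcal I(g_k).$$
The loss $\Delta$ is the conditional divergence of the deleted entries given the retained ones. By the log-Sobolev inequality it is at most half the sum of $\int(\partial_{ij}\psi)^2dP$ over the deleted entries. These terms do not depend on the row $i$, and each column is deleted with probability at most $K\sigma$. Thus
$$E(\Delta)\le\tfrac12(2Km/n+K\sigma)\,\mathcal I(g_k)\le\tfrac52K\sigma\,\mathcal I(g_k).$$
So (A3) holds with $\Lambda=2K/\delta$ and $\varepsilon=5K^2\sigma/\delta$, for which $b\Lambda\varepsilon\le C\eta^3$.

Apply Proposition A1 to $\varphi$, and average the resulting test over $W$. We obtain a test $\varphi_1$ based on $S_0$ and the data of $(n_0,S_0,1)$. Its size is at most $\alpha+n^{-2}$, and its average power is at least $\sum\pi(\theta)E_{\theta_{1-\delta}}(\varphi)-C\eta$.

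*Step* 2: *deletion pays for passing to ranks.* Now take $g_k=(n_k,S_k,1)$, and let $T_k$ be the ranks of the data of $g_k$. By Proposition A2 and Lemma A1(ii), condition (A3) holds with
$$\Lambda=C\ell^3/\sigma^2,\qquad\varepsilon=C\ell^4/(n\sigma^3).$$
Again $b\Lambda\varepsilon\le C\eta^3$. Each $T_k$ is a function of the full matrix of ranks and $S_k$.

Apply Proposition A1 to $\varphi_1$ and average over the random sets. This gives a rank test of size at most $\alpha+2n^{-2}$. Multiplying it by $\alpha/(\alpha+2n^{-2})$ makes the size at most $\alpha$ and costs at most $2/n$ in power. Hence, for every $\pi$, some rank test $T$ of size at most $\alpha$ satisfies
$$\sum_\theta\pi(\theta)\{E_\theta(T)-E_{\theta_{1-\delta}}(\varphi)\}\ge-C\eta.$$

*Step* 3: *one test for all alternatives.* The rank tests of size at most $\alpha$ form a compact convex subset of a finite-dimensional space. By the minimax theorem, for every finite set of alternatives one such test satisfies (3) on that set. The finite intersection property gives a test that satisfies (3) on the whole family. □

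### A·3. *Proof of Proposition* A1

*Proof.* We may assume that $b\Lambda\varepsilon\le1$. Put
$$t=16(b\Lambda)^{2/3}\varepsilon^{-1/3}\ge16\log n,\qquad t_k=2^kt.$$
We construct priors $\pi=\pi_K\ge\pi_{K-1}\ge\cdots\ge\pi_1$, with $\pi_k$ determined by $g_k,\ldots,g_K$, such that
$$D_+(\pi_k,g_k)\le t_k.\tag{A4}$$
For $k=K$ this follows from (A2), because $D_+\le D+1$.

Given $\pi_{k+1}$ with $k\ge1$, let $\psi_k$ and $\tilde\psi_k$ be the log-likelihood ratios for $(\pi_{k+1},g_k,T_k)$. Define
$$H_k=\{\theta\in\mathrm{supp}\,\pi_{k+1}:E_\theta(\psi_k)_+>t_k\},$$
and let $\pi_k$ be the restriction of $\pi_{k+1}$ to the complement of $H_k$. Restricting a prior decreases its likelihood ratio pointwise, so (A4) holds. If a prior vanishes, then all later terms are zero.

The quantities $\mathcal I$ and $\Delta$ are homogeneous of degree one in the prior. For a prior $\nu$ of mass $w\le1$, we have $w\{D(\nu/w)+1\}\le D_+(\nu)+2$. Therefore (A3) and (A4) give
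$$E\{\mathcal I(\pi_{k+1},g_k)\}\le3\Lambda t_k,\qquad E\{\Delta(\pi_{k+1},g_k,T_k)\}\le3\varepsilon t_k\qquad(0\le k<K).\tag{A5}$$

Let $\varphi_*$ reject when $\tilde\psi_k>t_k/4$ for some $1\le k<K$. By Markov's inequality its size is at most $\sum_{k\ge1}e^{-t_k/4}\le n^{-2}$.

For $\theta\in H_k$, Chebyshev's inequality and (A1), applied to $(\psi_k)_+$, give
$$P_\theta(\psi_k\le t_k/2)\le4b\,t_k^{-2}E_\theta|\nabla\psi_k|^2.$$
Under the mixture $P$ for $(\pi_{k+1},g_k)$, we have $\int e^{\tilde\psi_k-\psi_k}dP\le1$. Hence $\int(\psi_k-\tilde\psi_k)_+dP\le\Delta+1$, and
$$P(\psi_k-\tilde\psi_k>t_k/4)\le4(\Delta+1)/t_k.$$
Combining these bounds with (A5),
$$E\sum_{k=1}^{K-1}\sum_{\theta\in H_k}\pi(\theta)E_\theta(1-\varphi_*)\le\sum_{k=1}^{K-1}\Big(\frac{16b\Lambda}{t_k}+12\varepsilon\Big)\le13(b\Lambda\varepsilon)^{1/3}.$$

It remains to treat $\pi_1$. Let $\tilde\varphi=E_Q(\varphi\mid T_0)$, which has the same size as $\varphi$. For the mixture $P$ of $(\pi_1,g_0)$, Pinsker's inequality gives
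$$\int\tilde\varphi\,dP=\int\varphi\,e^{\tilde\psi}dQ\ge\int\varphi\,dP-\Delta(\pi_1,g_0,T_0)^{1/2}.$$
By (A5), the last term has expectation at most $(3\varepsilon t)^{1/2}\le7(b\Lambda\varepsilon)^{1/3}$. The test $\max(\varphi_*,\tilde\varphi)$ has the required properties. □

### A·4. *Proof of Proposition* A2

Fix $S$ and $j\in S$. Let $x=(x_1,\ldots,x_N)$ be column $j$ and let $Y$ be the other columns. Write $f=f_Y$ for the conditional density of $x$ given $Y$, relative to $\gamma_N$, and put $\bar f=E_{\gamma_N}(f\mid\text{ranks of }x)$. Define
$$\Delta_j=E\log\{f(x)/\bar f(x)\},\qquad\iota_j(N)=I(x_1;\text{ all other entries of the data}).$$

Let $\partial_i$ denote differentiation in $x_i$ for the Gaussian family, and in $u_i=\Phi(x_i)$ for the smooth family. With $\psi_N$ the log-likelihood ratio for $N$ rows,
$$\partial_i\psi_N=\partial_i\log f=E(s_i\mid\text{first }N\text{ rows}),\tag{A6}$$
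where $s_i$ is the corresponding derivative of the log-likelihood ratio of row $i$ given $\theta$. Put
$$V_j(N)=\begin{cases}E(\partial_1\psi_N)^2&\text{for the Gaussian family},\\E\{u_1(1-u_1)(\partial_1\psi_N)^2\}&\text{for the smooth family}.\end{cases}$$
By (A6) and Jensen's inequality, $V_j(N)$ is non-decreasing in $N$. Since $(\Phi')^2\le C\Phi(1-\Phi)$, in both families $\mathcal I\le Cn\sum_jV_j(N+m)$.

We shall prove that
$$\sum_j\Delta_j\le C\ell\,\frac nm\Big\{\sum_jV_j(N+m)+n^{-4}\Big\}.\tag{A7}$$
Lemmas A3 and A1(i) bound the expression in braces by $C\ell^3\{J(N+2m,S)+1\}/m$, and Lemma A1(iii) gives $\Delta\le\sum_j\Delta_j$. The proposition therefore follows from (A7).

*Proof of* (A7) *for the smooth family.* Represent uniform order statistics as $u_{(i)}=(\zeta_1+\cdots+\zeta_i)/\Xi$, where $\zeta_1,\ldots,\zeta_{N+1}$ are independent standard exponentials with sum $\Xi$. Each $\zeta_k$ is half the squared norm of a standard bivariate Gaussian vector. So for a density $h$ relative to their joint law, the Gaussian log-Sobolev inequality gives
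$$E(h\log h)\le E\Big\{h\sum_k\zeta_k(\partial\log h/\partial\zeta_k)^2\Big\}.$$

Apply this to $h=f/\bar f$, conditionally on $Y$ and the ranks of $x$. We have $\partial u_{(i)}/\partial\zeta_k=\{1(k\le i)-u_{(i)}\}/\Xi$, and the $k$th spacing has length $\zeta_k/\Xi$. With $\chi_y(u)=1(y\le u)-u$, it follows that
$$\sum_k\zeta_k\Big(\frac{\partial\log h}{\partial\zeta_k}\Big)^2=\frac1\Xi\int_0^1\Big\{\sum_i\chi_y(u_i)\partial_i\psi_N\Big\}^2dy.$$
The variable $\Xi$ is independent of the order statistics, and $E(1/\Xi)=1/N$. Lemma A2 and the identity $\int_0^1\chi_y(u)^2dy=u(1-u)$ now yield $\Delta_j\le4(N/m)V_j(N+m)$. □

*Proof of* (A7) *for the Gaussian family.* Given $\theta=N_d(0,R)$, let $\Omega=(R_{S,S})^{-1}$ and $v=v_j=\Omega_{jj}-1\in[0,1/\kappa]$. Then $s_i=x_i-\sum_{k\in S}\Omega_{jk}X_{ik}$ has variance $v$ and is uncorrelated with $x_i$. Thus the conditional density $f_\theta$ of $x$ given $(\theta,Y)$ satisfies
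$$\frac{f_\theta(x+h)}{f_\theta(x)}=\exp\big(v^{1/2}\langle\xi,h\rangle-v|h|^2/2\big),\tag{A8}$$
where, given $\theta$, the vector $\xi\sim\gamma_N$ is independent of $x$. The ratio $f(x+h)/f(x)$ is the posterior mean of (A8).

If $\lambda_i$ are the eigenvalues of $R_{S,S}$, then $\sum_jv_j=\sum_i(\lambda_i-1)^2/\lambda_i\le F/\kappa$. Hence the remainders $\tau_j\equiv E(v_j)e^{-4\ell}$ satisfy
$$\sum_j\tau_j\le Cn^{-4}.\tag{A9}$$

*Step* 1: *reduction to a Hellinger distance.* Let $x'$ have the same ranks as $x$ and fresh, independent Gaussian order statistics. Then $|x-x'|$ is the distance between two independent sorted Gaussian samples.

The squared quadratic Wasserstein distance between $\gamma_1$ and the empirical law of $N\ge3$ standard Gaussian variables has mean at most $CN^{-1}\log\log N$ (Bobkov & Ledoux, 2019). Sorting is 1-Lipschitz, so Gaussian concentration gives
$$E|x-x'|^2\le C\log N,\qquad\mathrm{pr}(|x-x'|^2>C\log N+y)\le e^{-y/C}.\tag{A10}$$

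Put $U=\log\{f(x)/f(x')\}$. Jensen's inequality gives $\Delta_j\le E(U)$, and $E(e^{-U})=1$. For $w\ge2$ we have the elementary bound
$$U-1+e^{-U}\le Cw(1-e^{-U/2})^2+2(U-w/2)_+.$$

Let $U_\theta=\log\{f_\theta(x)/f_\theta(x')\}$. By Jensen's inequality, $U$ is at most the posterior mean of $U_\theta$. By (A8),
$$|U_\theta|\le Cv^{1/2}(|x-x'|^2+\xi_0^2),$$
where $\xi_0$ is standard Gaussian given $(\theta,x,x')$. Take $w$ to be a large multiple of $\ell$. Then (A10) gives
$$E(U-w/2)_+\le E\{U_\theta^2\,1(U_\theta>w/2)\}\le C\tau_j.$$
Therefore
$$\Delta_j\le C\ell H+C\tau_j,\qquad H\equiv E_0\{f(x)^{1/2}-f(x')^{1/2}\}^2,\tag{A11}$$
where under $E_0$ the pair $(x,x')$ is independent of $Y$, and both retain their marginal laws.

*Step* 2: *radial and angular parts.* Write $x=\rho\omega$ and $x'=\rho'\omega'$ in polar form. The radii $\rho$, $\rho'$ and the pair $(\omega,\omega')$ are mutually independent. We move from $\rho\omega$ to $\rho'\omega$ and then to $\rho'\omega'$.

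The chi distribution satisfies the Poincaré inequality with constant one. The first move therefore has mean square at most
$$\tfrac12E\{\langle x,\nabla\log f\rangle^2/|x|^2\}.$$

For the second move, $P$ is invariant under $X\mapsto OX$ for every orthogonal $N\times N$ matrix $O$. So the law of the random function $f_Y$ is rotation-invariant. At any point of a sphere, its mean squared derivative is thus the same in all $N-1$ tangent directions.

Let $\vartheta$ be the angle between $\omega$ and $\omega'$. Since $|x-x'|^2\ge\rho\rho'|\omega-\omega'|^2$, the bound (A10) gives $E(\vartheta^2)\le CN^{-1}\log N$. The Cauchy–Schwarz inequality along the arc from $\omega$ to $\omega'$ bounds the mean square of the second move by
$$\frac{E(\vartheta^2)}{4(N-1)}E(|x|^2|\nabla\log f|^2).$$

Let $\mathcal B$ be the event $|x|^2\notin[N/2,2N]$. By (A6), the independence in (A8) and $\ell\le n^{1/2}$,
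$$E\{(1+|x|^2)|\nabla\log f|^21_{\mathcal B}\}\le N\,E(v)\,E\{(1+|x|^2)1_{\mathcal B}\}\le C\tau_j.$$
In particular,
$$E(|x|^2|\nabla\log f|^2)\le2N^2V_j(N)+C\tau_j,\tag{A12}$$
and we obtain
$$H\le CN^{-1}E\langle x,\nabla\log f\rangle^2+C(\log N)\{V_j(N)+\tau_j\}.\tag{A13}$$

*Step* 3: *the radial part.* Lemma A2 with $\chi(x)=x$ bounds $E\langle x,\nabla\log f\rangle^2$ by $4N^2m^{-1}E(x_1\partial_1\psi_{N'})^2$, where $N'=N+m$.

With $N'$ rows, the pair $(x,z)$, where $z=\nabla\log f$, has a law that is invariant under simultaneous rotation. By (A12) for $N'$ rows,
$$E(x_1^2z_1^2)=\frac{E(|x|^2|z|^2+2\langle x,z\rangle^2)}{N'(N'+2)}\le6V_j(N')+C\tau_j.$$
As $\log N\le\ell\le n/m$, the bound (A13) becomes $H\le C(n/m)\{V_j(N+m)+\tau_j\}$. Together with (A11) and (A9), this proves (A7). □

### A·5. *Proofs of Theorem* 3 *and Corollaries* 2 *and* 3

*Proof of Theorem* 3. Put $s=n^2$ and $M=\lceil\exp\{(n-1/2)s/2\}\rceil$. Let $p\ge M$ be a large power of two, and set $d=2p$ and $\rho=(s/p)^{1/2}$. Choose $M$ rows of a Hadamard matrix of order $p$.

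To each chosen row associate the Gaussian law with $p$ independent pairs of variables, whose correlations are $\rho$ times the entries of the row. These laws form $\Theta_n$. They belong to $\mathcal G(1/2,2,2n^2)$ once $\rho\le1/2$.

For one pair, the rank likelihood is a smooth function of $\rho$ on a finite sample space. Its score at zero is $\sum_ia(r_i)a(r_i')$, where $r$ and $r'$ are the two rank vectors and $a(i)$ is the mean of the $i$th Gaussian order statistic. Its Fisher information is $J_0=\{\sum_ia(i)^2\}^2/(n-1)$.

The sample mean of a standard Gaussian vector $x$ is independent of its ranks, so
$$\sum_ia(i)^2=n-E|x-E(x\mid r)|^2\le n-1.$$
Hence $J_0\le n-1$.

Let $p\to\infty$ with $n$ fixed, so that $p\rho^3\to0$. Taylor expansion in $\rho$ gives two facts about the rank likelihood ratios $L_1,\ldots,L_M$. First, under its own alternative, $\log L_e$ has mean tending to $J_0s/2$ and variance tending to $J_0s$. Second, distinct rows agree in exactly $p/2$ places, so for $e\ne e'$,
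$$E_Q(L_eL_{e'})=\{1+J_0\rho^2+O(\rho^3)\}^{p/2}\{1-J_0\rho^2+O(\rho^3)\}^{p/2}\to1.$$
For the oracle log-likelihood ratios of the shrunken alternatives, the limiting mean and variance are the same with $J_0$ replaced by $n(1-\delta)^2\in[n-1/4,\,n]$. For each $n$, choose $p$ so that all these limits are attained to within $1/n$.

The rank means lie at least $s/4-O(1)$ below $\log M$, and the oracle means lie at least $s/8-O(1)$ above it. All standard deviations are $O\{(ns)^{1/2}\}=o(s)$. Part (b) follows from Chebyshev's inequality and Lemma A4.

For (a), reject when some oracle likelihood ratio exceeds $nM$. The size is at most $1/n$, and the power tends to one by Chebyshev's inequality. □

*Proof of Corollary* 2. Choose $\delta\to0$ with $\eta\to0$, and fix $\lambda'\in(2,\lambda_1)$. Consider the oracle test that rejects when
$$\max_{j<k}\Big|n^{-1}\sum_iX_{ij}X_{ik}\Big|>\lambda'(\log d/n)^{1/2}.$$
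Under $H_0$ each product has moment generating function $(1-y^2)^{-1/2}$. Chernoff's bound shows that the size is at most $d^{\,2-\lambda'^2/2+o(1)}\to0$. Under any alternative each average has variance at most $2/n$. The power therefore tends to one uniformly over the shrunken version of $\Theta_1(\lambda_1)$.

Cai & Ma (2013, Theorem 2) give a test of asymptotic size $\alpha$ whose minimum power over $\|\Sigma-I_d\|_{\mathrm F}\ge\lambda(d/n)^{1/2}$ tends to $\Phi\{\lambda^2/2-\Phi^{-1}(1-\alpha)\}$ as $n,d\to\infty$. Take the maximum of the two tests, rescale it to have size at most $\alpha$, and apply Theorem 1. Letting $\lambda\uparrow\lambda_2$ gives the first assertion.

Now let $\lambda_1<2$. Consider the $M=d(d-1)/2$ matrices having a single correlation $\lambda_1(\log d/n)^{1/2}$. For distinct pairs, integrating out a column that belongs to only one of them gives $E_Q(L_eL_{e'})=1$. Under its own alternative, $\log L_e$ has mean $\{\lambda_1^2/2+o(1)\}\log d$ and variance $O(\log d)$. Since $\log M=\{2+o(1)\}\log d$, Lemma A4 applies. □

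*Proof of Corollary* 3. By Example 1, $\Theta\subset\mathcal S(\pi,3)$ for large $n$. Choose $\delta\to0$ with $\eta\to0$. Let $h(x)=2^{1/2}\cos\{\pi\Phi(x)\}$ and $h_\delta(x)=E\,h\{(1-\delta)^{1/2}x+\delta^{1/2}W\}$, with $W\sim\gamma_1$. The shrunken alternative has density
$$1+\lambda(\log d/n)^{1/2}\prod_{j\in B}h_\delta(x_j)$$
relative to $\gamma_d$. Here $h_\delta$ is bounded, has mean zero, and has second moment tending to one.

With or without shrinkage, the log-likelihood ratio thus has mean $\{\lambda^2/2+o(1)\}\log d$ and variance $O(\log d)$ under its own alternative. There are $M=d^{\,k+o(1)}$ alternatives, and $E_Q(L_eL_{e'})=1$ for $e\ne e'$.

If $\lambda^2<2k$, apply Lemma A4. If $\lambda^2>2k$, apply Theorem 2 to the test that rejects when some shrunken likelihood ratio exceeds $M/\alpha$. □

### A·6. *Auxiliary lemmas*

Lemmas A1–A3 use the notation of Section A·4, with a probability prior and $a=1$.

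LEMMA A1. *(i) We have $\sum_j\iota_j(N)\le J(N+m,S)/m$.*

*(ii) If $S'$ keeps each element of $S$ independently with probability $1-\sigma$, then $E\{J(N,S')\}\le D(N,S)/\sigma$.*

*(iii) If $T$ is the matrix of ranks, then $\Delta\le\sum_j\Delta_j$.*

*Proof.* Under the mixture, each column has independent standard Gaussian entries and the rows are exchangeable.

(i) With $N+m$ rows, the chain rule gives
$$I(x;Y)=\sum_iI(x_i;Y,x_1,\ldots,x_{i-1})\ge\sum_{i>N}\iota_j(i)\ge m\,\iota_j(N).$$
Sum over $j$.

(ii) Let $S_y$ keep each element with probability $y$, and put $G(y)=E\{D(N,S_y)\}$. Adding column $j$ to a set $B$ increases $D$ by $I(X_j;X_B)$. Hence $G'(y)=\sum_jE\{I(X_j;X_{S_y\setminus j})\}$, which is non-decreasing in $y$. It follows that
$$E\{J(N,S')\}=(1-\sigma)G'(1-\sigma)\le\{G(1)-G(1-\sigma)\}/\sigma\le G(1)/\sigma.$$

(iii) The loss $\Delta$ is the conditional divergence of the order statistics given the ranks. Under $Q$, the order statistics of the different columns are independent of each other and of the ranks. Expand $\Delta$ by the chain rule over columns. By convexity, the $j$th term can only increase if we condition on all the other columns, and it then equals $\Delta_j$. □

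LEMMA A2. *Let $m\le N$ and suppose that $\chi(x_1)s_1$ is square-integrable. Then*
$$E\Big\{\sum_{i=1}^N\chi(x_i)\partial_i\psi_N\Big\}^2\le\frac{4N^2}m\,E\{\chi(x_1)\partial_1\psi_{N+m}\}^2.$$
*The same holds with $u_i$ in place of $x_i$.*

*Proof.* Given $\theta$, the variables $\chi(x_i)s_i$ are independent. They have mean zero. Indeed, integrating the likelihood ratio of a row over its other coordinates gives the constant one, so $E(s_i\mid\theta,x_i)=0$.

Let $z_i=\chi(x_i)\partial_i\psi_{N+m}$. By (A6), $E(z_i\mid\text{first }N\text{ rows})$ equals $\chi(x_i)\partial_i\psi_N$ for $i\le N$, and zero for $i>N$. The sum in the lemma is therefore a conditional expectation of the contrast
$$Z=\sum_{i\le N}z_i-\frac Nm\sum_{i>N}z_i.$$
The $z_i$ are exchangeable and the coefficients sum to zero. Hence
$$E(Z^2)=(N+N^2/m)\{E(z_1^2)-E(z_1z_2)\}\le4N^2m^{-1}E(z_1^2).\qquad\square$$

LEMMA A3. *In both families, $\sum_jV_j(N)\le C\ell^3\{\sum_j\iota_j(N)+n^{-4}\}$.*

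*Proof.* Let $p$ be the conditional density of the first entry of column $j$ given all other entries, relative to its marginal law, and let $q=p^{1/2}$. Expand $q$ in the orthonormal polynomials of that law. These are Hermite polynomials in $x_1$ for the Gaussian family, and Legendre polynomials in $u_1$ for the smooth family.

Let $c_k$ be the expected square of the $k$th coefficient. Divergence dominates squared Hellinger distance, so
$$\sum_{k\ge1}c_k\le E\int(q-1)^2\le\iota_j(N).\tag{A14}$$
Faà di Bruno's formula gives
$$|q^{(r)}/q|\le\sum_{\mathcal P}|\mathcal P|!\prod_{B\in\mathcal P}|p^{(|B|)}/p|,\tag{A15}$$
where the sum is over the partitions $\mathcal P$ of $\{1,\ldots,r\}$. Moreover, $p^{(i)}/p$ is the posterior mean of the corresponding ratio given $\theta$.

*Gaussian family.* By (A8), the ratio given $\theta$ is $v^{i/2}\mathrm{He}_i(\xi_1)$, where $\mathrm{He}_i$ is the monic Hermite polynomial. Hypercontractivity gives $\|\mathrm{He}_i\|_y\le(yi)^{i/2}$ for $y\ge2$. Thus, for $i\le r$,
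$$\|p^{(i)}/p\|_{L^{2r/i}(P)}\le\{E(v^r)\}^{i/(2r)}(2r)^{i/2}.$$
Apply Hölder's inequality to each product in (A15), and use $\sum_{\mathcal P}|\mathcal P|!\le r^r$ and $v\le1/\kappa$. We obtain
$$\sum_{k\ge r}\frac{k!}{(k-r)!}c_k=E\int(q^{(r)})^2d\gamma_1\le E(v)(2r^3/\kappa)^r.$$

Take $r=\lceil4\ell\rceil$ and $k_0=4er^3/\kappa$. For $k>k_0$ we have $k!/(k-r)!\ge k(k_0/2)^{r-1}$, so $\sum_{k>k_0}kc_k\le k_0e^{-r}E(v)$. With (A14),
$$V_j(N)=4\sum_kkc_k\le4k_0\{\iota_j(N)+\tau_j\}.$$
Sum over $j$ and use (A9).

*Smooth family.* Condition (1) is inherited by marginal densities, so $|p^{(i)}/p|\le A^ii!$. Then (A15) gives $|q^{(r)}/q|\le A^rr!\,2^{r-1}\le(2Ar)^r$. Therefore
$$\sum_{k\ge r}\frac{(k+r)!}{(k-r)!}c_k=E\int_0^1\{u(1-u)\}^r(q^{(r)})^2du\le(2Ar)^{2r}.$$

Take $r=\lceil2\log(nd)\rceil$ and $k_0=4eAr\le C\ell$. For $k>k_0$, the weight on the left is at least $k(k+1)(k_0/2)^{2r-2}$. With (A14),
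$$V_j(N)=4\sum_kk(k+1)c_k\le Ck_0^2\{\iota_j(N)+(nd)^{-4}\}.$$
Sum over $j$. □

LEMMA A4. *Let $P_1,\ldots,P_M$ have likelihood ratios $L_1,\ldots,L_M$ relative to $Q$. Suppose that $E_Q(L_eL_{e'})\le1+o(1)$ uniformly over $e\ne e'$, and that $\max_eP_e(L_e>M/w)\to0$ for some $w\to\infty$. Then every test of size at most $\alpha$ has minimum power at most $\alpha+o(1)$.*

*Proof.* This is the usual truncated second-moment argument. Under $Q$, the variable $L'=M^{-1}\sum_eL_e1(L_e\le M/w)$ has mean $1-o(1)$ and second moment at most $1+o(1)+1/w$. So $L'\to1$ in $L^1(Q)$.

The difference $M^{-1}\sum_eL_e-L'$ is non-negative and has mean $o(1)$. Hence the total variation distance between $M^{-1}\sum_eP_e$ and $Q$ tends to zero. □

## REFERENCES

ARIAS-CASTRO, E., BUBECK, S. & LUGOSI, G. (2015). Detecting positive correlations in a multivariate sample. *Bernoulli* **21**, 209–41.

BAKRY, D., GENTIL, I. & LEDOUX, M. (2014). *Analysis and Geometry of Markov Diffusion Operators*. Cham: Springer.

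BELL, C. B. & DOKSUM, K. A. (1965). Some new distribution-free statistics. *Ann. Math. Statist.* **36**, 203–14.

BERTHET, Q. & RIGOLLET, P. (2013). Optimal detection of sparse principal components in high dimension. *Ann. Statist.* **41**, 1780–815.

BOBKOV, S. & LEDOUX, M. (2019). One-dimensional empirical measures, order statistics, and Kantorovich transport distances. *Mem. Am. Math. Soc.* **261**, no. 1259.

CAI, T. T. & MA, Z. (2013). Optimal hypothesis testing for high dimensional covariance matrices. *Bernoulli* **19**, 2359–88.

CHEN, J. & WU, Y. (2026). Sharp regret-Hellinger bounds for Gaussian empirical Bayes via polynomial approximation. arXiv:2605.02070.

DRTON, M., HAN, F. & SHI, H. (2020). High-dimensional consistent independence testing with maxima of rank correlations. *Ann. Statist.* **48**, 3206–27.

HAN, F., CHEN, S. & LIU, H. (2017). Distribution-free tests of independence in high dimensions. *Biometrika* **104**, 813–28.

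HAN, T. S. (1978). Nonnegative entropy measures of multivariate symmetric correlations. *Info. Contr.* **36**, 133–56.

HOFF, P. D., NIU, X. & WELLNER, J. A. (2014). Information bounds for Gaussian copulas. *Bernoulli* **20**, 604–22.

JIANG, W. & ZHANG, C.-H. (2009). General maximum likelihood empirical Bayes estimation of normal means. *Ann. Statist.* **37**, 1647–84.

KLAASSEN, C. A. J. & WELLNER, J. A. (1997). Efficient estimation in the bivariate normal copula model: normal margins are least favourable. *Bernoulli* **3**, 55–77.

KUDEKAR, S., KUMAR, S., MONDELLI, M., PFISTER, H. D., ŞAŞOĞLU, E. & URBANKE, R. (2017). Reed–Muller codes achieve capacity on erasure channels. *IEEE Trans. Info. Theory* **63**, 4298–316.

LEUNG, D. & DRTON, M. (2018). Testing independence in high dimensions with sums of rank correlations. *Ann. Statist.* **46**, 280–307.

ONATSKI, A., MOREIRA, M. J. & HALLIN, M. (2013). Asymptotic power of sphericity tests for high-dimensional data. *Ann. Statist.* **41**, 1204–31.

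SEGERS, J., VAN DEN AKKER, R. & WERKER, B. J. M. (2014). Semiparametric Gaussian copula models: geometry and efficient rank-based estimation. *Ann. Statist.* **42**, 1911–40.

STANNAT, W. (2000). On the validity of the log-Sobolev inequality for symmetric Fleming–Viot operators. *Ann. Prob.* **28**, 667–84.

WANG, H., LIU, B., FENG, L. & MA, Y. (2024). Rank-based max-sum tests for mutual independence of high-dimensional random vectors. *J. Economet.* **238**, 105578.

ZHAO, P., WANG, H. & FENG, L. (2026). Rank-based tests for mutual independence of high-dimensional random vectors via $L_q$ norm. arXiv:2605.25380.
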